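# The maximum agreement subtree of two random binary trees has exact order $n^\beta$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\kappa_n$ be the size of a maximum agreement subtree of two independent uniform binary trees with $n$ labelled leaves. Aldous conjectured that $\mathbb E\kappa_n=n^{\beta+o(1)}$ for some $\beta<1/2$. We prove the stronger statement that $\mathbb E\kappa_n$ is within constant factors of $n^\beta$, and that $\kappa_n/n^\beta$ and its reciprocal have stretched exponential tails. We also show that $\beta<1/2-8\cdot10^{-6}$. The previous upper bound on the growth rate was $1/2-10^{-338}$.

## 1. Introduction

All trees are binary, with labelled leaves and no planar order. For a set $A$ of labels, $T|A$ is the subtree of $T$ spanned by $A$, with vertices of degree two suppressed. Two trees *agree on* $A$ if $T|A=T'|A$. Let $\kappa_n$ be the largest size of a set on which two independent uniform unrooted trees on $[n]=\{1,\dots,n\}$ agree.

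### Previous results

Bryant, McKenzie and Steel [7] proved that $\mathbb E\kappa_n=O(\sqrt n)$. Budzinski and Sénizergues [8] improved this to $\kappa_n\le n^{1/2-\varepsilon}$ with high probability, where $\varepsilon=10^{-338}$. They did not expect their method to reach a value such as $10^{-6}$.

Lower bounds on $\mathbb E\kappa_n$ were proved with exponent $1/8$ by Bernstein et al. [5], $0.366$ by Aldous [3], and $0.4464$ by Khezeli [10].

Aldous [2] conjectured that $\mathbb E\kappa_n=n^{\beta+o(1)}$ for some $\beta<1/2$. In [3] he noted the lack of "any methodology to prove such a $\beta$ exists". To my knowledge, existence has remained open; see [4] for a recent account.

### New results

**Theorem 1.** There are constants $\beta,c,C>0$ such that, for all $n\ge1$ and $t\ge1$,
$$c\,n^\beta\le\mathbb E\kappa_n\le C\,n^\beta
\qquad\text{and}\qquad
\mathbb P\big(\kappa_n\notin[n^\beta/t,\ t\,n^\beta]\big)\le Ce^{-t^c}.$$

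**Theorem 2.** The exponent satisfies $\beta\le\frac12-\frac1{120002}$.

These prove Aldous's conjecture and also exclude logarithmic corrections. Together with [10] they give $0.4464<\beta<0.499992$. The proofs use neither [8] nor [10]. We do not determine $\beta$, and we do not prove that $\kappa_n/n^\beta$ converges in law.

### Method

Our spinal decomposition resembles that of Bertoin and Mallein [6]. To study a tree with dependent branches, they change measure so that a spine is distinguished, in the tradition of [11]. The data along the spine then form a Pólya urn, and the subtrees hanging from it are conditionally independent copies of the model.

Here the spine is the finite tree spanned by some distinguished leaves, and the urn is the classical one behind [1, 12]. The difficulty is that the spine of an *optimal* agreement subtree depends on both trees in full. We show that it can be replaced, at small cost, by a spine drawn from a small pool of auxiliary leaves. We can then sum over the possible spines, applying the urn description to each. A multiscale induction gives $\mathbb E\kappa_{mn}\asymp\mathbb E\kappa_m\,\mathbb E\kappa_n$. This comparison of two scales is similar in spirit to Ding and Gwynne's work on Liouville first passage percolation [9].

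Theorem 2 applies a spinal change of measure to one high moment. The gain comes from the mismatch of branch masses in the two trees, as in [3, 8].

## 2. The spinal decomposition

Uniform trees are consistent under restriction. We may therefore take $T,T'$ to be independent consistent families of uniform trees on the finite subsets of a countable label set. This set contains $\mathbb N$, two *marks* $\circ,\bullet$, and infinitely many further labels. Write $\bar A=A\cup\{\circ,\bullet\}$.

Let $I$ be a finite set of labels other than the marks. Define $\kappa(I)$, $Y(I)$ and $X(I)$ as the largest size of a set $A\subseteq I$ such that the trees agree on $A$, on $A\cup\{\circ\}$ and on $\bar A$, respectively. The marked versions appear in [3, 10]. All three quantities increase with $I$, and $X\le Y\le\kappa$. A subscript $n$ means $I=[n]$. Put
$$x_n=\mathbb EX_n .$$
Then $X_n\ge1$ for $n\ge1$, and $x_1=1$. In Sections 2–5, $c$ and $C$ are positive absolute constants that may change from line to line.

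For finite $B$ with $|B|\ge2$, we call $T|B$ a *spine*. Each label outside $B$ attaches to one of its $2|B|-3$ edges. The labels attached to an edge $e$ form the *cell* of $e$. The *cell tree* of $e$ is the part of $T$ carrying these labels, with the two ends of $e$ as extra leaves.

**Lemma 3** (classical; see [1, 12]). Fix $B$ and condition on $T|B$. There is a Dirichlet$(\frac12,\dots,\frac12)$ vector $(W_e)$ such that, given $W$, the other labels attach independently, choosing $e$ with probability $W_e$. Given $W$ and all attachments, the cell trees are independent and uniform.

*Proof.* Insert the other leaves one at a time, each on a uniformly chosen edge. A cell tree carrying $m$ labels has $2m+1$ edges. So the sequence of chosen cells is a Pólya urn that starts with one ball of each colour and adds two at each draw. Its de Finetti measure is the stated Dirichlet law. Given this sequence, each insertion is uniform within its cell tree. ∎

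A *matched spine* is a bijection $\bar B\to\bar B'$ that fixes the marks and carries $T|\bar B$ to $T'|\bar B'$. Its *size* is $|B|$, and we identify corresponding edges.

Let $I$ be disjoint from $\bar B\cup\bar B'$. Define $X_e(I)$ as the largest size of a set $A\subseteq I$ that lies in the cell of $e$ in both trees, and such that the two cell trees agree on $A$ together with the ends of $e$. Gluing these sets along the spine gives
$$X(I)\ge\sum_eX_e(I).\tag{1}$$

Fix a bijection and condition on its being a matched spine. By Lemma 3, given the attachments, the $X_e(I)$ are independent. Each has the law of $X_{N_e}$, where $N_e$ counts the labels of $I$ lying in both cells of $e$.

**Lemma 4.** There is an integer $a\ge1$ such that, with $\alpha=1/a$,
$$\frac mn\,x_n\le x_m\le2\Big(\frac mn\Big)^\alpha x_n\qquad(1\le m\le n).$$

*Proof.* For the first inequality, intersect an optimal set with a uniform $m$-subset of $[n]$.

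For the second, use the spine on $\{\circ,\bullet,1\}$, which is always matched. By (1),
$$x_{2^am}\ge3\,\mathbb P(N\ge m)\,x_m,$$
where $N$ is $\mathrm{Bin}(2^am-1,WW')$ and $W,W'$ are independent Beta$(\frac12,1)$ variables. For large $a$, Chebyshev's inequality gives $\mathbb P(N\ge m)\ge2/3$ for all $m$. Thus $x_{2^am}\ge2x_m$. Iterate and use monotonicity. ∎

## 3. Tail bounds

**Proposition 5.** For all $n\ge1$ and $t\ge1$,
$$\mathbb P(\kappa_n>tx_n)+\mathbb P(X_n<x_n/t)\le Ce^{-t^c}.$$
In particular, $x_n\le\mathbb E\kappa_n\le Cx_n$.

*Proof.* Put
$$k_n=\mathbb E\kappa_n,\qquad k_n^*=\max_{1\le m\le n}(n/m)^\alpha k_m,\qquad Q_p(n)=\max_{1\le m\le n}\frac{\|\kappa_m\|_p}{k_m^*}.$$
Then $1\le k_m^*\le(m/n)^\alpha k_n^*$ for $1\le m\le n$.

Take a set $H$ of $L$ auxiliary labels outside $[n]$. The spines $T|H$ and $T'|H$ have $d=2L-3$ edges each. Let $M\ge1$ be the maximum of $\kappa(D\cap[n])$ over their $2d$ cells $D$.

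Let $p=ar$, where $r\ge2$ is an integer, and suppose $n\ge d\ge3r$. Let $n_e$ count the labels of $[n]$ in the cell of an edge $e$ of $T|H$. Then $\mathbb E\sum_e(n_e/n)^r$ is the probability that $r$ independent uniform elements of $[n]$ lie in a single cell. By the urn description, this is at most
$$\prod_{j=1}^{r-1}\Big(\frac jn+\frac{2j+1}d\Big)\le\Big(\frac{3r}d\Big)^{r-1}.$$
Given the attachments in $T$, the value of $\kappa$ on that cell has the law of $\kappa_{n_e}$. Its $p$-th moment is therefore at most $(Q_p(n)k_n^*)^p(n_e/n)^r$. Summing over the cells of both trees gives
$$\|M\|_p\le2(3r/d)^{\alpha/2}\,Q_p(n)\,k_n^*.\tag{2}$$

**Step 1: moments.** Give each pair $(D,D')$, consisting of one cell from each tree, the weight $\kappa(D\cap D'\cap[n])$. Let $Z$ be the maximum, over all matchings of $p$ such pairs, of the smallest weight in the matching. Given the attachments, the weights in a matching are independent, with means at most $k_n$. Bounding the $p$-th power of their minimum by their product gives $\mathbb EZ^p\le d^{2p}k_n^p$.

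The pairs of weight greater than $Z$ contain no matching of size $p$, so they are covered by at most $2p$ cells. Hence
$$\kappa_n\le2pM+d^2Z.$$
Let $d$ be the least odd integer that is at least $3r(8p)^{2a}$. By (2),
$$\|\kappa_n\|_p\le\big(\tfrac12Q_p(n)+d^4\big)k_n^*.$$
This also holds when $n<d$, since $\kappa_n\le n$. It follows that
$$Q_p(n)\le2d^4\le Cp^C\quad\text{for all }n.\tag{3}$$

**Step 2: comparison with $x_n$.** Now let $L$ be arbitrary again. Let $A$ attain $\kappa_n$, and suppose $|A|>4M$. In the common tree on $A$, call the set of leaves on one side of an edge a *side*.

A minimal side $A_1$ with more than $M$ leaves has at most $2M$ leaves. Its complement likewise contains a side $A_2$ with $M<|A_2|\le2M$. Put $A_0=A\setminus(A_1\cup A_2)$, which is nonempty.

In $T|([n]\cup H)$, choose pendant subtrees that meet $A$ exactly in $A_1$ and in $A_2$. They are disjoint. Each contains a label of $H$, since otherwise $A_1$ or $A_2$ would lie in one cell, contrary to the definition of $M$. Call these labels $i,j$, and choose $i',j'$ in the same way for $T'$.

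The trees $T|(A_0\cup\{i,j\})$ and $T'|(A_0\cup\{i',j'\})$ coincide after renaming. Indeed, both are the common tree on $A_0$ together with one leaf of $A_1$ and one of $A_2$. For fixed $i,j,i',j'$, the largest size of a subset of $[n]$ with this property has the law of $X_n$. Since $|A_0|\ge\kappa_n-4M$, we obtain
$$k_n\le L^4x_n+4\,\mathbb EM.$$

Apply (2) and (3) with $r=2$, and take $L$ to be a large constant. This gives $k_n\le L^4x_n+k_n^*/2$ for all $n$, the case $n<d$ again being trivial. Lemma 4 then yields $k_n^*\le2L^4x_n+k_n^*/2$, so $k_n^*\le Cx_n$. Now (3) gives $\|\kappa_n\|_p\le Cp^Cx_n$, and Markov's inequality gives the upper tail.

**Step 3: the lower tail.** By Step 2 and the Paley–Zygmund inequality, $\mathbb P(X_m\ge x_m/2)\ge c$ for all $m$. We may assume that $t$ is large, and also that $t\le n$, because $X_n\ge1$.

Let $L=\lfloor t^{1/3}\rfloor$ and use the two spines on $[L]\cup\{\circ,\bullet\}$. For $i\le L$, consider the edge ending at leaf $i$ in each spine. Let $W_i,W_i'$ be the masses of these edges, and let $N_i$ count the labels of $[n]$ in both of their cells.

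Represent the Dirichlet vectors as normalized independent Gamma$(\frac12)$ variables. Outside probability $Ce^{-cL}$, both normalizing sums are at most $3L$, and at least $cL$ indices $i$ have both gamma variables at least $1$. These indices satisfy $W_iW_i'\ge1/(9L^2)$. Since $n\ge L^3$, Chernoff's bound shows that they all have $N_i\ge n/(36L^2)$, outside a further probability $Ce^{-cL}$.

Suppose the two cell trees at $i$ agree on a set $A$ together with their ends. Then $T$ and $T'$ agree on $\bar A$, since both marks lie beyond the inner end. So, given the attachments, $X_n$ is at least the maximum of independent variables with the laws of $X_{N_i}$. By Lemma 4,
$$\mathbb P\big(X_n<x_n/(72L^2)\big)\le Ce^{-cL}.$$
This proves the lower tail. ∎

## 4. Replacing the optimal spine

This section is deterministic. Fix a set $A$ such that $T$ and $T'$ agree on $\bar A$, and let $t\ge1$ be an integer. Call $B\subseteq A$ *$t$-fine* if every cell of $T|\bar B$ contains at most $3t$ labels of $A$. Call an edge *$t$-heavy* if its cell contains at least $t$ labels of $A$.

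**Lemma 6.** Let $B$ be an inclusion-minimal $t$-fine set. For each $i\in B$, the neighbour of $i$ in $T|\bar B$ is an end of a $t$-heavy edge. Moreover, $|B|\le4|A|/t$.

*Proof.* Deleting $i$ from $B$ merges $i$ and the three cells at its neighbour into one cell, and changes no other cell. The new cell has more than $3t$ labels of $A$, so one of the three edges was heavy. There are at most $|A|/t$ heavy edges, and each serves at most four leaves $i$. ∎

**Lemma 7.** Let $H$ be a finite set disjoint from $\bar A$, and let $M\ge1$ and $t\ge40M$ be integers. Suppose that every cell of $T|\bar H$ and of $T'|\bar H$ contains at most $M$ labels of $A$. Then there is a matched spine with $B,B'\subseteq H$, of size $b\le4|A|/t$, such that
$$|A|\le6Mb+\sum_e\min\{X_e(A),3t\}.$$

*Proof.* Put $u=M+1$, and let $B_1$ be a minimal $u$-fine set. For each $u$-heavy edge $f$ of $T|\bar B_1$, choose a representative $r_f\in A$ in its cell. Let $P$ be the set of representatives.

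We claim that $P$ is $t$-fine. Work in $S=T|(\bar B_1\cup P)$. By Lemma 6, every $i\in B_1$ is within distance three in $S$ of a leaf in $P$. Suppose $i$ lies in the cell of an edge $e$ of $T|\bar P$. Every path from $i$ to $P$ meets an end of $e$, so $i$ is within distance three of one of these two ends.

Each end is a leaf of the cell tree, and so has at most four other leaves of that tree within distance three. Thus the cell contains at most $8$ labels of $B_1$, and it consists of at most $17$ edges of $S$. Each edge of $S$ carries at most $3u$ labels of $A$. The cell therefore has at most $8+51u\le118M\le3t$ labels of $A$, proving the claim.

Choose a minimal $t$-fine set $G\subseteq P$. By Lemma 6, $b=|G|\le4|A|/t$.

For $r_f\in G$, the cell of $f$ in $T$ contains some label $i_f\in H$. Otherwise $f$ would remain an edge of $T|(\bar B_1\cup H)$. Its more than $M$ labels of $A$ would then lie in a single cell of $T|\bar H$, which is impossible. In the same way, the cell of $f$ in $T'$ contains some $i_f'\in H$.

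Obtain $A_0$ from $A$ by deleting the labels in these $b$ cells. This removes at most $3ub\le6Mb$ labels. Put $B=\{i_f\}$ and $B'=\{i_f'\}$. After renaming $i_f$ and $i_f'$ as $r_f$, both $T|(\bar A_0\cup B)$ and $T'|(\bar A_0\cup B')$ equal $T|(\bar A_0\cup G)$.

Hence $i_f\mapsto i_f'$ defines a matched spine. The number of labels of $A_0$ in the cell of an edge $e$ is at most $X_e(A)$. It is also at most $3t$, since $G$ is $t$-fine. Summing over $e$ completes the proof. ∎

## 5. Proof of Theorem 1

**Proposition 8.** For all positive integers $g,h,n$,
$$\frac{x_{gn}}{x_g}\le C\,\frac{x_{hn}}{x_h}.$$

*Proof.* For $\lambda>0$, take disjoint label sets $I,F$, independent of the trees, whose sizes are independent Poisson variables with means $g\lambda$ and $h\lambda$. Set
$$U=U_\lambda=X(I)/x_g,\qquad V=V_\lambda=X(F)/x_h.$$

Let $R\ge R_0$, where $R_0$ is a large absolute constant. Call a probability *negligible* if it is at most $Ce^{-R^c}$, uniformly in $g,h,\lambda$. Proposition 5 gives two estimates:
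$$\lambda\le R^{1/4}\ \Longrightarrow\ \mathbb P\big(\kappa(I)>R^{1/2}x_g\big)\text{ is negligible},\tag{4}$$
$$\lambda\ge R^{1/4}\ \Longrightarrow\ \mathbb P\big(V<\lambda^{\alpha/2}\big)\text{ is negligible}.\tag{5}$$
For (4), we have $|I|\le N=\lfloor2gR^{1/4}\rfloor$ outside negligible probability, and $x_N\le2R^{1/4}x_g$ by Lemma 4. For (5), we have $|F|\ge N=\lceil h\lambda/2\rceil$ outside negligible probability, and $x_N\ge\lambda^\alpha x_h/4$.

Put $K=24(4a+1)+1$. For $\theta\ge1$, let $\mathcal S(R,\theta)$ be the statement
$$\mathbb P\big(\min\{U_\lambda,R\}>\theta V_\lambda+R^{3/4}\big)\le R^{-K}\quad\text{for all }g,h,\lambda.$$
By (4) and (5), $\mathcal S(R,R)$ holds. We shall prove, with $R_0$ independent of $\theta$, that
$$\mathcal S(R,\theta)\ \Longrightarrow\ \mathcal S\Big(R^2,\ \frac\theta{1-48R^{-1/4}}\Big).\tag{6}$$

If $\lambda\ge R^{4a}$, then (5) gives $V\ge R^2$ outside negligible probability, which suffices. So assume $\lambda<R^{4a}$. Fix a set $H$ of $L=\lceil R^{4a+1}\rceil$ auxiliary labels, disjoint from $I$, $F$ and the marks.

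**All cells are small.** Each cell of $T|\bar H$ or $T'|\bar H$ has a Beta$(\frac12,L)$ mass. This exceeds $R^{-4a}$ with probability at most $(1-R^{-4a})^L\le e^{-R}$. Given a smaller mass, the number of labels of $I$ in the cell is Poisson with mean at most $g$. By Lemma 3, (4) and a union bound, outside negligible probability every cell $D$ satisfies
$$\kappa(I\cap D)\le M:=\lceil R^{1/2}x_g\rceil.\tag{7}$$

**No spine has three bad edges.** Consider matched spines with $B,B'\subseteq H$. Put $U_e=X_e(I)/x_g$ and $V_e=X_e(F)/x_h$. Call the edge $e$ *bad* if
$$\min\{U_e,R\}>\theta V_e+R^{3/4}.$$

Fix a bijection, and condition on its being a matched spine, on its shape, and on the masses $W,W'$. By Lemma 3 and Poisson thinning, the pairs $(U_e,V_e)$ are independent. Each has the law of $(U,V)$ at parameter $\lambda W_eW_e'$. So, by $\mathcal S(R,\theta)$, three given edges are all bad with probability at most $R^{-3K}$.

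An edge of a spine is determined by at most four leaves: for each end, take the end itself if it is a leaf, and otherwise one leaf from each of the two outer branches. Any sub-spine containing these leaves has the same edge, with the same values $U_e,V_e$. Hence, if some matched spine has three bad edges, then so does one of size at most $12$. There are at most $13L^{24}$ candidate bijections, each giving at most $25$ edges. The probability that some matched spine has three bad edges is therefore at most
$$CL^{24}R^{-3K}\le CR^{-2K-1}.$$

**The induction step.** With probability at least $1-R^{-2K}$, (7) holds and every matched spine from $H$ has at most two bad edges. On this event, apply Lemma 7 to a set attaining $X(I)$, with $t=\lfloor Rx_g/3\rfloor$. The resulting spine has size $b\le16U/R$ and $2b+1$ edges. Using (1) for $F$,
$$\begin{aligned}
U&\le12R^{1/2}b+\sum_e\min\{U_e,R\}\\
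&\le12R^{1/2}b+\theta V+(2b+1)R^{3/4}+2R\\
&\le\theta V+3R+48R^{-1/4}U.
\end{aligned}$$
Since $3R/(1-48R^{-1/4})\le(R^2)^{3/4}$, this proves (6).

**Conclusion.** Start from $\mathcal S(R,R_0^2)$ for $R\in[R_0,R_0^2)$, and iterate (6). Then $\mathcal S(R,\theta_*)$ holds for every $R\ge R_0$, where
$$\theta_*=R_0^2\prod_{j\ge0}\big(1-48R_0^{-2^j/4}\big)^{-1}<\infty.$$

Take $\lambda=n$, and put $\rho=x_{gn}/x_g\le n$ and $R=\delta\rho$, where $\delta$ is a small absolute constant. If $R<R_0$, the proposition follows from $x_{hn}/x_h\ge1$.

Otherwise $n$ is large, so $|I|\ge gn/2$ with probability at least $0.9$. Lemma 4 and Proposition 5 then give $\mathbb P(U\ge R)\ge3/4$, provided $\delta$ is small enough. By $\mathcal S(R,\theta_*)$, with probability at least $1/2$ we have $\theta_*V\ge R-R^{3/4}\ge R/2$. On the other hand, Lemma 4 gives $x_N\le(1+N/(hn))\,x_{hn}$ for every $N$. Therefore
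$$\frac{\delta\rho}{4\theta_*}\le\mathbb EV\le\frac{2x_{hn}}{x_h}.\qquad∎$$

*Proof of Theorem 1.* Taking $h=1$, and then $g=1$, in Proposition 8 gives
$$C^{-1}x_mx_n\le x_{mn}\le Cx_mx_n.$$
Fix $n\ge2$. Iterating along powers of $n$ and using monotonicity,
$$\frac{\log(x_n/C)}{\log n}\le\liminf_{N\to\infty}\frac{\log x_N}{\log N}\le\limsup_{N\to\infty}\frac{\log x_N}{\log N}\le\frac{\log(Cx_n)}{\log n}.$$
Letting $n\to\infty$ shows that the limit exists. Call it $\beta$; by Lemma 4, $\beta\ge\alpha>0$. The same display then gives $C^{-1}n^\beta\le x_n\le Cn^\beta$. Proposition 5 and the inequality $\kappa_n\ge X_n$ finish the proof. ∎

## 6. Proof of Theorem 2

Set
$$q=30000,\qquad p=q+\tfrac12,\qquad\gamma=\frac q{2p}=\frac12-\frac1{120002},\qquad\Delta=\frac1{40000}.$$
Let $\Gamma_n=\max_{1\le k\le n}\|Y_k\|_p/k^\gamma$. We shall show that
$$\mathbb EY_n^p\le(0.97+o(1))\,(\Gamma_nn^\gamma)^p.\tag{8}$$
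This forces $\Gamma_n=\Gamma_{n-1}$ for all large $n$. Hence $x_n\le\|Y_n\|_p=O(n^\gamma)$, and $\beta\le\gamma$.

Restrict both trees to $[n]\cup\{\circ\}$ and root them at $\circ$. A *clade* is the set of labels below a vertex. A *split* is an ordered partition $(S_0,S_1,S_2)$ of $[n]$ in which $S_1,S_2$ are sibling clades; $S_0$ may be empty. In this section the letter $C$ denotes sets of labels. We use the following immediate fact.

**(F)** Given that a fixed set $C$ is a clade, the rooted tree on $C$ and the tree obtained by contracting $C$ to a leaf are independent and uniform.

### Step 1: change of measure

Let $D=(D_0,D_1,D_2)$ be the split of $T$ with $1\in D_1$ and $2\in D_2$. Put $y_j=|D_j|/n$ and $z_j=\sqrt{y_j}$.

Apply Lemma 3 to the spine on $\{\circ,1,2\}$. Given $D$, each tree $T|(D_j\cup\{\circ\})$ is uniform. Also, $y$ converges in law to Dirichlet$(\frac12,\frac12,\frac12)$. Equivalently, $z$ converges to a uniform point of the positive octant of the unit sphere.

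Counting triples of leaves by their most recent common ancestor gives
$$\sum_{\text{splits}}|S_1||S_2|\big(|S_1|+|S_2|-2\big)=\tfrac23\,n(n-1)(n-2).$$
A split separates exactly $|S_1||S_2|$ ordered pairs of labels, and $Y_n$ is invariant under simultaneous relabelling of the trees. Hence
$$\mathbb EY_n^p=\mathbb E\Big[\frac32\cdot\frac{|D_1|+|D_2|-2}{n-2}\,Y_n^p\Big]\le\mathbb E[\omega Y_n^p],\qquad\omega:=\tfrac32(y_1+y_2).\tag{9}$$

### Step 2: a bounded list of options in $T'$

Let $\xi$ be an independent uniform variable on $[0,1]$, and put $\ell_k=(k+\xi)\Delta$ for $k\ge1$. A clade $C$ of $T'$ is *small* if $|C|\le\ell_1n$. It has *level* $k$ if $\ell_kn<|C|\le\ell_{k+1}n$. We take $n\ge1/\Delta$, so that single leaves are small.

Since $2\ell_k\ge\ell_{k+1}$, a clade of level $k$ has at most one child of that level. So the clades of level $k$ form disjoint *chains*, each with a bottom $C^-$ and a top $C^+$. The total number $N$ of chains satisfies
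$$N\le\sum_{k\le1/\Delta}\frac1{k\Delta}\le\frac{12}\Delta.\tag{10}$$

We now list *options*. Each has a mass vector $m=(m_0,m_1,m_2)$ and values $Z_0,Z_1,Z_2$.

- **(a)** For each chain, take the two splits $(C_0,C_1,C_2)$ with $C_1\cup C_2=C^-$. Put $m_j=|C_j|/n$ and $Z_j=Y(D_j\cap C_j)$.
- **(b)** For each chain, of level $k$ say, take
$$(C_0,C_1,C_2)=([n]\setminus C^-,\ C^+,\ C^+\setminus C^-),\qquad m=(1-\ell_k,\ \ell_k+\Delta,\ \Delta),$$
and also the option with coordinates $1$ and $2$ exchanged. Again $Z_j=Y(D_j\cap C_j)$. Note that $|C_j|\le m_jn$.
- **(c)** Take one further option, with $m=(1,3\Delta,3\Delta)$ and $Z_0=Y(D_0)$. For $j=1,2$, let $Z_j$ be the maximum of $Y(D_j\cap C)$ over the maximal small clades $C$.

We claim that
$$Y_n\le\max_{\text{options}}(Z_0+Z_1+Z_2).\tag{11}$$
Let $A$ attain $Y_n$, and put $A_j=A\cap D_j$. If $A_1\cup A_2$ is empty, option (c) works. Otherwise let $P$ be the smallest clade of $T'$ containing $A_1\cup A_2$. Since the rooted trees agree on $A$, we have $P\cap A_0=\emptyset$.

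If $P$ is small, use (c). If not, $P$ belongs to a chain, and we use (b) when $A_1$ or $A_2$ is empty. When both are nonempty, they lie in different children of $P$. Then (a) works if $P=C^-$. If $P\ne C^-$, one child contains $C^-$, and (b) works. This proves (11).

### Step 3: the moment bound

For each option put $s_j=(y_jm_j+n^{-1/4})^\gamma$. By convexity,
$$\Big(\sum_jZ_j\Big)^p\le\Big(\sum_js_j\Big)^{p-1}\sum_js_j\,(Z_j/s_j)^p.$$
Sum over options and take expectations given $D$ and $\xi$. We claim that, for large $n$, replacing each $(Z_j/s_j)^p$ by $(\Gamma_nn^\gamma)^p$ gives an upper bound. We treat each $j$ separately.

Specify an option of type (a) by its split. Specify one of type (b) by its level, its ordering, and by $C^-$, $C^+$ or both, according as $C_j$ is $[n]\setminus C^-$, $C^+$ or $C^+\setminus C^-$. These data determine $m$.

For a clade of a given size, being the bottom of a chain depends only on the tree inside it. Being the top depends only on the tree outside it. So by (F), given that the specified option is present, $T'|(C_j\cup\{\circ\})$ is uniform. The conditional mean of $Z_j^p$ is thus at most $\Gamma_n^p|D_j\cap C_j|^{\gamma p}$.

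Averaging over relabellings of $T'$ makes $|D_j\cap C_j|$ hypergeometric. By Hoeffding's inequality, its $L^{\gamma p}$ norm is at most $ny_jm_j+O(\sqrt n)$. This proves the claim for (a) and (b).

For (c), the case $j=0$ is immediate. Let $j\in\{1,2\}$ and $u=3\Delta y_j+n^{-1/4}$. The maximal small clades partition $[n]$ and have sizes at most $2\Delta n$. Given this partition, the rooted trees on them are uniform. So the conditional mean of $Z_j^p$ is at most $\Gamma_n^p\sum_C|D_j\cap C|^{\gamma p}$. Outside probability $ne^{-c\sqrt n}$, every $|D_j\cap C|$ is at most $2un/3$, and then
$$\sum_C|D_j\cap C|^{\gamma p}\le ny_j\,(2un/3)^{\gamma p-1}\le\frac{(2/3)^{\gamma p-1}}{3\Delta}(un)^{\gamma p}\le\tfrac12(un)^{\gamma p}.$$
The exceptional event contributes $o(1)$ to the mean of this sum, so the claim holds here too.

By (10), deleting the terms $n^{-1/4}$ changes $\sum_{\text{options}}(\sum_js_j)^p$ by a uniform $o(1)$. Since $q=2\gamma p$, concavity gives
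$$\Big(\sum_j(y_jm_j)^\gamma\Big)^p\le3^{p-q}\langle z,\sqrt m\rangle^q,$$
where $\sqrt m$ is taken coordinatewise. Combining this with (9) and (11),
$$\frac{\mathbb EY_n^p}{(\Gamma_nn^\gamma)^p}\le\sqrt3\ \mathbb E\sum_{\text{options}}\omega\,\langle z,\sqrt m\rangle^q+o(1).\tag{12}$$

### Step 4: evaluation

The vector $z$ is independent of the list of mass vectors, so we first average over $z$.

Let $v$ be a unit vector with nonnegative coordinates. On the unit sphere, the variable $t=\langle z,v\rangle$ has area element $2\pi\,dt$. The average of $z_1^2+z_2^2$ over the circle at height $t$ is at most $v_1^2+v_2^2+1-t^2$. Enlarging the octant, of area $\pi/2$, to the hemisphere $t\ge0$ gives
$$\lim_{n\to\infty}\mathbb E\big[\omega\langle z,v\rangle^q\big]\le6\int_0^1(v_1^2+v_2^2+1-t^2)\,t^q\,dt\le\frac6q\Big(v_1^2+v_2^2+\frac2q\Big).$$
The convergence is uniform in $v$, by equicontinuity. Each option has total mass $\sigma=m_0+m_1+m_2\ge1$, so its contribution to the expectation in (12) is at most
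$$\frac6q\,\sigma^{q/2}\Big(m_1+m_2+\frac2q\Big)+o(1).$$

- For (a), $\sigma=1$ and $m_1+m_2=|C^-|/n$.
- For (b), $\sigma^{q/2}\le e^{q\Delta}=e^{3/4}<2.12$ and $m_1+m_2\le|C^-|/n+2\Delta$.
- For (c), $\sigma^{q/2}\le e^{9/4}<10$, and the contribution is below $10^{-6}+o(1)$.

It remains to bound $\mathbb E\sum_{\text{chains}}|C^-|/n$. By exchangeability, this is the expected number of chains with $1\in C^-$. Each such chain gives a distinct split $S$ of $T'$ with $1\in S_1$ and $|S_1|\le\ell_kn<|S_1|+|S_2|$ for some $k$. For a given split, the probability over $\xi$ of this last condition is at most $\min\{1,|S_2|/(\Delta n)\}$.

Among the splits with $1\in S_1$, a second uniform label selects $S$ with probability $|S_2|/(n-1)$. Also, the limit of $z_2$ is uniform on $[0,1]$. Therefore
$$\mathbb E\sum_{\text{chains}}\frac{|C^-|}n\le\mathbb E\,\frac1{\max\{y_2,\Delta\}}\ \longrightarrow\ \int_0^1\frac{dz}{\max\{z^2,\Delta\}}=\frac2{\sqrt\Delta}-1=399.$$

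By (10), $2N/q\le32$ and $2\Delta N\le24$. Each chain gives two options of type (a) and two of type (b). So the right side of (12) is at most
$$\sqrt3\,\Big(\frac{12}{30000}\big[(399+32)+2.12\,(399+32+24)\big]+10^{-6}\Big)+o(1).$$
The constant equals $0.558241\sqrt3<0.97$. This proves (8) and Theorem 2. ∎
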